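\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Problem}{Problem}
\theoremstyle{remark}
\newtheorem*{Remarks}{Remarks}
\def\sn{\operatorname{sn}}
\def\qn{\operatorname{qn}}
\def\E{\mathbb E}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cF{\mathcal F}
\def\cP{\mathcal P}

\begin{document}

\title[Crossings, nestings, and rearrangements of fillings]
{Crossings, nestings, and rearrangements of fillings:
queue number is not bounded by stack number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The symmetry between increasing and decreasing chains in fillings of
Ferrers shapes implies that as many graphs on $\{1,2,\dots,N\}$ avoid
$k$-crossings as avoid $k$-nestings. We show that, nevertheless, large
crossings cannot be traded for large nestings in the following sense:
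there are graphs whose edges split into three noncrossing sets, and
which have arbitrarily large nestings in every ordering of their
vertices. Thus queue number is not bounded by stack number. This
answers a question of Heath, Leighton and Rosenberg from 1992, and the
number three is best possible. We also construct $0$-$1$-fillings of
rectangles which consist of five increasing chains and one decreasing
chain, and which have long chains of both kinds however their rows and
columns are permuted. The proofs use entropy to attach a local
orientation to a linear order on a cyclic group.
\end{abstract}

\maketitle

\section{Introduction}

Chen, Deng, Du, Stanley and Yan \cite{CDDSY} discovered that crossings
and nestings play symmetric roles in the enumeration of matchings and
set partitions. Krattenthaler \cite{Kr} explained this by means of
growth diagrams, and extended it to a symmetry between increasing and
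decreasing chains in fillings of arbitrary Ferrers shapes. For
triangular shapes, \cite[Theorem~13 and Eq.~(5.2)]{Kr} says that the
graphs on $\{1,2,\dots,N\}$ with a given number of edges and no
$k$-crossing are exactly as numerous as those with no $k$-nesting.
Related results, refinements and extensions are due to Jonsson
\cite{Jo}, de~Mier \cite{dM} and Rubey \cite{Ru}. The last section of
\cite{Kr} asks what lies behind these coincidences.

Here we investigate whether the symmetry is more than one of numbers.
Are the graphs without large crossings, after a reordering of their
vertices, the same as the graphs without large nestings? This question
is not among those listed in \cite{Kr}, and it is in fact older. Heath,
Leighton and Rosenberg \cite{HLR,HR} raised it in 1992 in the language
of linear layouts. They asked whether the \emph{stack number} of a
graph is bounded by a function of its \emph{queue number}, and whether
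its queue number is bounded by a function of its stack number.
Dujmovi\'c, Eppstein, Hickingbotham, Morin and Wood \cite{DEHMW} gave a
negative answer to the first question. For the second, the evidence was
partly positive: graphs of stack number two are planar, and planar
graphs have bounded queue number \cite{DJMMUW}. Dujmovi\'c and Wood
\cite{DW} had reduced the question to graphs of stack number three.
Further reformulations were found by Katheder, Kaufmann, Pupyrev and
Ueckerdt \cite{KKPU}. As far as we know, the question has remained open.

We show that its answer is negative: there are graphs of stack number
three and arbitrarily large queue number. The precise statement is
Theorem~\ref{thm:graphs} in Section~\ref{sec:results}. It is
accompanied by Theorem~\ref{thm:rect}, which says that one decreasing
chain in a filling of a rectangle cannot, in general, be removed by
permuting rows and columns, even if the rest of the filling consists of
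five increasing chains.

One obstacle is the symmetry itself. Large queue number is usually
established by counting, and counting ordered graphs cannot distinguish
crossings from nestings. Our obstruction is a lack of orientability. In
Section~\ref{sec:maps} we reduce both theorems to a statement about
reflections of a cyclic group, Theorem~\ref{thm:key}. This is proved in
Section~\ref{sec:orient}. We show there that a suitable linear order on
the group has a local orientation near most points and at most scales,
and that a map made of few increasing pieces must respect it. Enough
reflections cannot all do so. Section~\ref{sec:open} collects some open
problems.

Several of our tools are borrowed. The use of a binary tree to pass
from many stacks to three is due to Dujmovi\'c and Wood \cite{DW}, and
it rests on a layout of products going back to Bernhart and Kainen
\cite{BK}. Fillings of rectangles with chains of both kinds were
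singled out in this context in \cite{KKPU}. Our expanders are those of
Alon and Roichman \cite{AR}. Finding a good scale by the chain rule for
entropy is a familiar device; see, for instance, \cite{HS,Ta}. All
proofs are given in full.

\section{Crossings, nestings, and chains in fillings}
\label{sec:results}

Graphs are finite and simple. Let $\prec$ be a linear order on the
vertices of a graph. The edges $\{x_1,y_1\},\dots,\{x_k,y_k\}$ form a
\emph{$k$-crossing} if
$$x_1\prec\dots\prec x_k\prec y_1\prec\dots\prec y_k,$$
and they form a \emph{$k$-nesting} if
$$x_1\prec\dots\prec x_k\prec y_k\prec\dots\prec y_1.$$
A set of edges is a \emph{stack} if it contains no $2$-crossing, and a
\emph{queue} if it contains no $2$-nesting. The \emph{stack number}
$\sn(G)$ is the least number of stacks into which the edges of $G$ can
be partitioned, the minimum being taken over all orders. The
\emph{queue number} $\qn(G)$ is defined in the same way with queues.

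Nesting is a partial order on the edges. By Mirsky's theorem (a poset
with no chain of $k+1$ elements is a union of $k$ antichains), $\qn(G)$
is therefore the least $k$ such that some order has no
$(k+1)$-nesting. An order with $k$ stacks has no $(k+1)$-crossing.
Conversely, in an order with no $(k+1)$-crossing, the number of stacks
needed is bounded by a function of $k$ \cite{Gy}.

For chains we use the terminology of \cite{Kr}. A \emph{NE-chain} in a
$0$-$1$-filling is a sequence of $1$'s, each weakly above and weakly to
the right of its predecessor. In a \emph{ne-chain} both comparisons are
strict. In a \emph{se-chain}, each $1$ is strictly below and strictly
to the right of its predecessor, and the smallest rectangle containing
the chain must lie in the shape. A graph on $\{1,2,\dots,N\}$ is
encoded by a filling of a triangular shape, the edge $\{x,y\}$ with
$x<y$ giving a $1$ in column $x$ and in row $y$ from the top. Crossings
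then become se-chains, and nestings become ne-chains.

\begin{Theorem}\label{thm:graphs}
There is a constant $c>0$ such that, for every sufficiently large $N$,
there exists a graph $G$ on $N$ vertices with
$$\sn(G)\le3\qquad\text{and}\qquad
\qn(G)\ge\exp\left(c\,\frac{(\log N)^{1/3}}{\log\log N}\right).$$
In particular, queue number is not bounded by any function of stack
number.
\end{Theorem}

So the filling of the triangle which encodes $G$ has no se-chain of
length $4$, while every relabelling of the vertices produces a long
ne-chain. For rectangles we may even permute rows and columns
independently.

\begin{Theorem}\label{thm:rect}
For every $k$ there is a $0$-$1$-filling of a rectangle with the
following two properties.
\begin{enumerate}
\item Its $1$'s are covered by five NE-chains and one se-chain.
\item Every filling obtained from it by permuting rows and columns
contains a se-chain of length $k$ and a ne-chain of length $k$.
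\end{enumerate}
\end{Theorem}

\begin{Remarks}
(1) By \cite{DJMMUW}, three stacks cannot be replaced by two in
Theorem~\ref{thm:graphs}. Together with \cite{DEHMW}, the theorem shows
that neither of the two parameters bounds the other.

(2) The \emph{mixed page number}, which allows stacks and queues at the
same time, is at most the stack number. Hence it does not bound the
queue number either. This answers a question of Alam, Bekos, Gronemann,
Kaufmann and Pupyrev \cite{ABGKP}.
\end{Remarks}

\section{Reflections and truncations}\label{sec:maps}

A map $f$ between finite linearly ordered sets is called
\emph{$k$-increasing} if its domain can be partitioned into at most $k$
classes, on each of which $x\prec y$ implies $f(x)\preceq f(y)$. By
Mirsky's theorem, this holds if there are no $x_0\prec\dots\prec x_k$
with $f(x_0)\succ\dots\succ f(x_k)$.

\begin{Lemma}\label{lem:basic}
{\rm(i)} A composition of a $k$-increasing map and a $k'$-increasing
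map is $kk'$-increasing.

{\rm(ii)} Suppose that an ordered graph has no $(k+1)$-nesting. Let $f$
be a map defined on some of its vertices, such that $f(x)$ is always
equal or adjacent to $x$. Then $f$ is $(2k+1)$-increasing.

{\rm(iii)} Suppose that a filling of a rectangle has no se-chain of
length $k+1$. Order its columns from left to right and its rows from
bottom to top. Let $f$ map some columns to rows, or some rows to
columns, so that $x$ and $f(x)$ always meet in a $1$. Then $f$ is
$k$-increasing.
\end{Lemma}

\begin{proof}
For (i), classify $x$ by its own class and by the class of its image.
For (ii), split the domain according to whether $f(x)=x$,
$f(x)\succ x$ or $f(x)\prec x$. In either of the last two parts, a
sequence of $k+1$ elements whose order is reversed by $f$ gives a
$(k+1)$-nesting. In (iii), such a sequence gives a se-chain.
\end{proof}

Let $M=2^n$, and let $X=\mathbb Z/M\mathbb Z$, which we identify with
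$\{0,1,\dots,M-1\}$. We consider the \emph{reflections} and the
\emph{truncations}
$$\rho_t(x)=t-x\quad(t\in X),\qquad
\tau_i(x)=2^i\lfloor x/2^i\rfloor\quad(0\le i\le n).$$
In the natural order of $X$, each of these maps $f$ defines a stack
$\{\{x,f(x)\}:f(x)\ne x\}$. Indeed, a reflection gives one nesting on
$[0,t]$ and one on $[t+1,M-1]$, and a truncation gives stars on
disjoint intervals.

Only a few reflections will be needed. Below, $\E$ with a subscript
denotes the uniform average over the indicated variables.

\begin{Lemma}\label{lem: exp}
Let $m=13(n+2)$. There are $t_1,\dots,t_m\in X$ such that, for all
functions $\phi,\psi:X\to\mathbb R$,
\begin{equation}\label{eq:exp}
\E_{x,x'}|\phi(x)-\psi(x')|\le2\,\E_{a,x}|\phi(x)-\psi(t_a-x)|,
\end{equation}
where $x,x'$ range over $X$ and $a$ over $\{1,\dots,m\}$.
\end{Lemma}

\begin{proof}
Choose the $t_a$ independently and uniformly. Let $\chi$ be a
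nontrivial character of $X$. By Hoeffding's inequality, each of the
real and imaginary parts of $\E_a\chi(t_a)$ has absolute value at least
$1/3$ with probability at most $2e^{-m/18}$. Since $4Me^{-m/18}<1$,
there is a choice with $|\E_a\chi(t_a)|\le1/2$ for all nontrivial
$\chi$. The operator $(T\psi)(x)=\E_a\psi(t_a-x)$ sends $\chi$ to
$(\E_a\chi(t_a))\overline\chi$. So it has $L^2$-norm at most $1/2$ on
functions of mean zero.

Let $\phi,\psi$ be indicator functions with means $\alpha,\beta$. The
left-hand side of \eqref{eq:exp} is
$\Lambda=\alpha(1-\beta)+\beta(1-\alpha)$. The average on the
right-hand side is
$$\alpha+\beta-2\,\E_x\bigl[\phi(x)(T\psi)(x)\bigr]
\ge\Lambda-\sqrt{\alpha(1-\alpha)\beta(1-\beta)}\ge\Lambda/2.$$
The general case follows by applying this to the indicator functions of
$\{\phi>\lambda\}$ and $\{\psi>\lambda\}$, and integrating over
$\lambda$.
\end{proof}

We fix such elements $t_1,\dots,t_m$ for every $n$. The following
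theorem is the core of the paper.

\begin{Theorem}\label{thm:key}
There is a constant $c_0>0$ such that the following holds for all
sufficiently large $n$. Let $\prec$ be any linear order on $X$. If
$\tau_1,\dots,\tau_n$ and $\rho_{t_1},\dots,\rho_{t_m}$ are all
$k$-increasing as maps from $(X,\prec)$ to itself, then
$k\ge2^{c_0n^{1/3}}$.
\end{Theorem}

We prove it in Section~\ref{sec:orient}. What matters here is that the
bound grows faster than any power of the number of maps.

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
Let $h$ be minimal with $2^h\ge n+m$, and take a complete binary tree
of depth $h$. Assign a map $f_v:X\to X$ to each leaf $v$, so that all
maps of Theorem~\ref{thm:key} occur. The remaining leaves receive the
identity.

The graph $G$ has vertices $(v,x)$, where $v$ is a node of the tree and
$x\in X$. We call $\{v\}\times X$ the \emph{block} of $v$. For every
edge $vw$ of the tree we join $(v,x)$ to $(w,x)$ for all $x$. For every
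leaf $v$ we join $(v,x)$ to $(v,f_v(x))$ whenever these are distinct.

Arrange the blocks in depth-first order of the tree, an order in which
no two tree edges cross. Order each block naturally if its depth is
even, and in reverse if its depth is odd. The edges of $G$ belonging to
one tree edge then form a nesting. Colour the tree edges properly with
three colours, and give each edge of $G$ between two blocks the colour
of its tree edge. Tree edges of the same colour are disjoint and do not
cross, so each colour class is a stack. The edges inside the block of a
leaf $v$ form a stack. Give them a colour different from that of the
tree edge at $v$. No other edge of this colour has an end in the block,
so no crossing is created. Hence $\sn(G)\le3$.

Now take any order of the vertices of $G$ with no $(k+1)$-nesting. Its
restriction to the block of the root defines an order $\prec$ on $X$.
Each $f_v$ is a composition of $2h+1$ maps between blocks: $h$ steps
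down to $v$, one step inside the block of $v$, and $h$ steps back. By
Lemma~\ref{lem:basic}, $f_v$ is $(2k+1)^{2h+1}$-increasing.
Theorem~\ref{thm:key} gives
$$(2h+1)\log_2(2k+1)\ge c_0n^{1/3}.$$
We have $h=O(\log n)$, and $G$ has $\Theta(n2^n)$ vertices. The theorem
follows on taking $n$ as large as possible for the given $N$ and adding
isolated vertices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rect}]
Let $h$ be the least even integer with $2^h\ge n+m+1$. To the leaves of
a complete binary tree of depth $h$ assign the truncations, the
translations $x\mapsto x+t_a+1$, and, exactly once, the map
$\iota(x)=M-1-x$. The remaining leaves receive the identity.

Each node of even depth gives a block of $M$ rows, and each node of odd
depth gives a block of $M$ columns. The blocks are ordered by depth,
and from left to right within each depth. After all these columns we
add a block $v'$ of $M$ columns for each leaf $v$, in the order of the
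leaves. Each block is indexed by $X$ in the natural order. For every
tree edge $vw$ and every $x$ we put a $1$ where $(v,x)$ meets $(w,x)$.
For every leaf $v$ and every $x$ we put $1$'s where the column $(v',x)$
meets the rows $(v,x)$ and $(v,f_v(x))$.

Classify the tree edges by the parity of the depth of the parent, and
by whether the child is a left or a right child. Each of the four
classes gives a NE-chain. The $1$'s in the columns $v'$ are covered by
one se-chain (for $\iota$) and three NE-chains. Of the latter, one
serves for the rows $(v,x)$, and two for the maps $f_v\ne\iota$, each
of which consists of at most two weakly increasing pieces. The two
chains from tree edges with a parent of even depth use neither the leaf
rows nor the columns $v'$. Hence two of the three new NE-chains can be
appended to them. This proves (1).

Suppose that rows and columns are permuted so that there is no se-chain
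of length $k+1$. Let $\prec$ be the resulting order on the block of the
root. Going down to $v$, across to $v'$, back to $v$ and up again, we
see from Lemma~\ref{lem:basic} that each $f_v$ is
$k^{2h+2}$-increasing. Since $\rho_{t_a}(x)=\iota(x)+t_a+1$, all maps
of Theorem~\ref{thm:key} are $k^{4h+4}$-increasing. Thus
$(4h+4)\log_2k\ge c_0n^{1/3}$, which fails for fixed $k$ and large $n$.
The assertion for ne-chains follows by reversing the order of the
columns.
\end{proof}

\section{The local orientation of a linear order}\label{sec:orient}

Throughout this section, $\prec$ is an order on $X$ for which all maps
of Theorem~\ref{thm:key} are $k$-increasing.

The idea is as follows. Starting at a point $x$, we move some distance
forward or backward in the order $\prec$, and we record the approximate
displacement in the group $X$. This gives two probability
distributions, $\nu_x^+$ and $\nu_x^-$. For the natural order, the
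first lives on the positive displacements and the second on the
negative ones. We show that the truncations force the two distributions
to be far apart (Lemma~\ref{lem:sep}). On the other hand, the
reflections transport them (Lemma~\ref{lem:refl}), and by
\eqref{eq:exp} this forces them to be close.

We write $\|\mu-\mu'\|=\frac12\sum_z|\mu(z)-\mu'(z)|$ for the total
variation distance. Entropies $H$ are measured in bits; we use only the
chain rule and Pinsker's inequality (see \cite{CT}). The part of a
partition $\cP$ which contains $x$ is denoted by $\cP(x)$.

\subsection{Segments and arcs}

For $0\le p\le n$, let $\cP_p$ be the partition of $X$ into intervals
of $2^p$ consecutive elements with respect to $\prec$. We call its
parts \emph{segments}. For $\omega\in X$, let $\cA_p^\omega$ be the
partition of $X$ into the \emph{arcs}
$$\omega+2^pa+\{0,1,\dots,2^p-1\},\qquad 0\le a<M/2^p.$$
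Let $\cF_p^\omega$ be the common refinement of $\cP_p$ and
$\cA_p^\omega$. We call its parts \emph{atoms}. In each of the three
families, the partition becomes coarser as $p$ increases. The
truncations enter the proof only through the next lemma.

\begin{Lemma}\label{lem:atoms}
For all $p$ and $\omega$, the partition $\cF_p^\omega$ has at most
$4kM/2^p$ atoms.
\end{Lemma}

\begin{proof}
Let $x$ run, in the order $\prec$, through one of the $k$ classes on
which $\tau_p$ is weakly increasing. Both $\cP_p(x)$ and $\tau_p(x)$
are weakly increasing, and each takes at most $M/2^p$ values. So the
pair takes at most $2M/2^p$ values. Hence $\cF_p^0$ has at most
$2kM/2^p$ atoms. Finally, each arc of $\cA_p^0$ meets at most two arcs
of $\cA_p^\omega$.
\end{proof}

\subsection{The forward and the backward distribution}

Let $q\ge2^{12}$ be an integer, which will be fixed at the end. Put
$$\eta=q^{-1/4},\qquad g=\lceil\log_2(qk)\rceil,\qquad L=qg,\qquad
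D=g+L^2.$$
All constants implied by $O(\cdot)$ are absolute; in particular, they
do not depend on $q$. We assume that
\begin{equation}\label{eq:assume}
n\ge LD,
\end{equation}
and we shall reach a contradiction if $q$ is large enough.

A \emph{scale} is a pair $(j,r)$ with $j,r\in\{0,1,\dots,L-1\}$. With
it we associate the integers
$$i=jD,\qquad I=i+D,\qquad p=i+g+rL.$$
They satisfy $i+g\le p$ and $p+L\le I\le n$.

Let $V\subseteq X$, $x\in V$ and $u\in\mathbb Z$. We write
$x\oplus_Vu$ for the element of $V$ which lies $u$ places after $x$ in
the order $\prec$, counting cyclically within $V$. Given a scale, a
sign $\sigma\in\{+,-\}$ and a real number $s\ge0$, let
$\mu_s^\sigma(x,V)$ be the distribution of
$$(x\oplus_V\sigma u)-x+\xi\ \in X.$$
Here $u$ is uniform on $\{1,\dots,\lceil2^s\rceil\}$, and $\xi$ is
independent of $u$ and uniform on the integers in
$[-2^{i+g},2^{i+g}]$. We define
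$$\mu^\sigma(x,V)=\frac1L\int_p^{p+L}\mu_s^\sigma(x,V)\,ds,\qquad
\nu_x^\sigma=\E_\omega\,\mu^\sigma\bigl(x,\cA_I^\omega(x)\bigr),\qquad
\nu^\sigma=\E_x\,\nu_x^\sigma.$$
The dependence on the scale is suppressed in this notation. For a
distribution $\mu$ on $X$, let $\mu^*$ be its image under
$z\mapsto-z$.

For fixed $\omega$ and $u$, the map
$x\mapsto x\oplus_{\cA_I^\omega(x)}u$ is a permutation of $X$. Its
inverse is obtained by replacing $u$ by $-u$. Since $\xi$ is symmetric,
it follows that, at every scale,
\begin{equation}\label{eq:swap}
(\nu^-)^*=\nu^+.
\end{equation}

\subsection{The two distributions are far apart}

\begin{Lemma}\label{lem:sep}
For every $j$ we have $\E_{r,x}\|\nu_x^+-\nu_x^-\|\ge1-O(1/q)$.
\end{Lemma}

\begin{proof}
Fix a scale. Choose $x,\omega\in X$, a sign $\sigma$, and
$s\in[p,p+L]$, uniformly and independently. Choose $u$ and $\xi$ as
above, and put
$$V=\cA_I^\omega(x),\qquad y=x\oplus_V\sigma u,\qquad z=y+\xi.$$
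Given $x$ and $\sigma$, the difference $z-x$ has distribution
$\nu_x^\sigma$. So any rule for guessing $\sigma$ from $(x,z)$ succeeds
with probability at most $\frac12(1+\E_x\|\nu_x^+-\nu_x^-\|)$. It
suffices to give a rule whose error probability, averaged over $r$, is
$O(1/q)$.

The point $y$ is uniform and independent of $\xi$. Hence the joint
distribution of $(y,z)$ does not depend on $r$. Given $z$, there are at
most three possibilities for the arc $\cA^0_{i+g}(y)$. Moreover, by
Lemma~\ref{lem:atoms},
$$H\bigl(\cP_{i+g}(y)\mid\cA^0_{i+g}(y)\bigr)
=H\bigl(\cF^0_{i+g}(y)\bigr)-\log_2(M/2^{i+g})\le\log_2(4k).$$
Therefore $H(\cP_{i+g}(y)\mid z)\le\log_2(12k)\le g$. Put
$$\gamma_r=H\bigl(\cP_p(y)\mid z,\cP_{p+L}(y)\bigr)
=H\bigl(\cP_p(y)\mid z\bigr)-H\bigl(\cP_{p+L}(y)\mid z\bigr).$$
The sum of the $\gamma_r$ telescopes, so that
$\E_r\gamma_r\le g/L=1/q$. A distribution of entropy $H$ has a value of
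probability at least $2^{-H}\ge1-H$. Consequently there is a function
$\Phi$ such that
\begin{equation}\label{eq:guess}
\Phi\bigl(z,\cP_{p+L}(y)\bigr)=\cP_p(y)
\end{equation}
holds with probability at least $1-\gamma_r$.

With probability $1-2/q$ we have $s\in[p+g,p+L-g]$. For such $s$, we
have $2^p\le u\le2^{p+L-g}$ except with probability at most
$2^{-g}\le1/q$. Next, the common refinement of $\cA_I^\omega$ and
$\cP_{p+L}$ is coarser than $\cF^\omega_{p+L}$. So it has at most
$4kM/2^{p+L}$ parts. Hence, except with probability at most
$4k2^{-g}\le4/q$, at least $2^{p+L-g}$ elements of $V\cap\cP_{p+L}(x)$
lie on side $\sigma$ of $x$.

Outside these exceptional events, the count from $x$ to $y$ does not
wrap around, so that $y\succ x$ if and only if $\sigma=+$. Furthermore,
$\cP_{p+L}(y)=\cP_{p+L}(x)$, while $\cP_p(y)\ne\cP_p(x)$ because
$u\ge2^p$. We therefore guess $\sigma=+$ if and only if the segment
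$\Phi(z,\cP_{p+L}(x))$ lies after $x$. By \eqref{eq:guess}, the error
probability is at most $\gamma_r+7/q$.
\end{proof}

\subsection{Restriction to a class}

The next lemma is the main step. It says that, at most scales, the
distributions at $x$ hardly change if we see only the points in the
class of $x$. This holds for an arbitrary partition into $k$ classes,
and the error does not grow with $k$.

\begin{Lemma}\label{lem:thin}
Let $\cC$ be any partition of $X$ into at most $k$ classes. For all
$\omega$, $r$ and $\sigma$, we have
$$\E_{j,x}\,\bigl\|\mu^\sigma\bigl(x,\cA_I^\omega(x)\bigr)
-\mu^\sigma\bigl(x,\cA_I^\omega(x)\cap\cC(x)\bigr)\bigr\|=O(\eta).$$
\end{Lemma}

\begin{proof}
We treat $\sigma=+$; the other case is symmetric. We omit the
superscript $\omega$.

\smallskip
\emph{Step 1. Densities.} For $C\in\cC$, let $\alpha_C(y)$ be the
density of $C$ in the atom $\cF_I(y)$, and let $\beta_C(y)$ be its
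density in the smaller atom $\cF_i(y)$. Put
$$e_j=\E_y\sum_{C\in\cC}|\beta_C(y)-\alpha_C(y)|,\qquad
\delta_j=H\bigl(\cC(y)\mid\cF_I(y)\bigr)
-H\bigl(\cC(y)\mid\cF_i(y)\bigr),$$
where $y$ is uniform on $X$. The sum of the $\delta_j$ telescopes and
is at most $\log_2k\le g$. Thus $\E_j\delta_j\le1/q$. Now $\delta_j$ is
the average over $y$ of the relative entropy of $(\beta_C(y))_C$ with
respect to $(\alpha_C(y))_C$. Pinsker's inequality gives
$e_j^2\le2\delta_j$, and so
\begin{equation}\label{eq:ej}
\E_j\,e_j\le\sqrt{2/q}=\sqrt2\,\eta^2.
\end{equation}

\emph{Step 2. Good points.} Fix $j$. An atom $A$ of $\cF_I$ is an
interval, with respect to $\prec$, of the arc of $\cA_I$ which contains
it. The nonempty intersections of $A$ with the segments of $\cP_i$ will
be called \emph{slices}. Each slice has at most $2^i$ elements and is a
union of atoms of $\cF_i$. A \emph{run} is a union of consecutive
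slices of one atom $A$.

Let $x\in A\cap C$, and write $\alpha=\alpha_C(x)$ for the density of
$C$ in $A$. We call $x$ \emph{good} if the following conditions hold:
\begin{enumerate}
\item[(a)] $\alpha\ge2^{-g}$;
\item[(b)] at least $2^{I-g}$ elements of $A$ come after $x$;
\item[(c)] every run $J$ containing $x$ satisfies
$\sum_{y\in J}|\beta_C(y)-\alpha|\le\eta\alpha|J|$.
\end{enumerate}
Condition (a) fails for a proportion at most $k2^{-g}\le1/q$ of all
points. By Lemma~\ref{lem:atoms}, condition (b) fails for a proportion
at most $4k2^{-g}\le4/q$.

For (c), fix $A$ and $C$, and consider the runs in $A$ which violate
the inequality. Each of them satisfies
$$|J\cap C|=\sum_{y\in J}\beta_C(y)
\le\alpha|J|+\sum_{y\in J}|\beta_C(y)-\alpha|
\le(1+\eta^{-1})\sum_{y\in J}|\beta_C(y)-\alpha|.$$
Runs are intervals of $A$. So a minimal subfamily of the violating runs
with the same union covers no point more than twice. We sum over this
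subfamily, and then over $A$ and $C$. It follows that (c) fails for a
proportion at most $2(1+\eta^{-1})e_j$ of all points. By
\eqref{eq:ej}, the proportion of points which are not good, averaged
over $j$, is $O(\eta)$.

\smallskip
\emph{Step 3. Comparison at a good point.} Let $x\in A\cap C$ be good,
let $V=\cA_I(x)$, and let $s\in[p+g,p+L-g]$. We claim that
\begin{equation}\label{eq:shift}
\bigl\|\mu_s^+(x,V)-\mu^+_{s+\log_2\alpha}(x,V\cap C)\bigr\|=O(\eta).
\end{equation}

Put $\ell=\lceil2^s\rceil$, and let $W$ consist of the $\ell$ elements
which follow $x$ in $V$. Since $\ell\le2^{I-g}$, condition (b) gives
$W\subseteq A$. Condition (a) gives
\begin{equation}\label{eq:large}
\alpha\ell\ge2^p\ge2^{i+g}\ge q\,2^i.
\end{equation}
Let $J$ be the smallest run containing $x$ and $W$. Then
$|J\setminus W|\le2^{i+1}\le2\alpha\ell/q$, and in particular
$|J|\le2\ell$.

For every arc $B\in\cA_i$, the set $J\cap B$ is a union of atoms of
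$\cF_i$. Hence $|J\cap B\cap C|=\sum_{y\in J\cap B}\beta_C(y)$. We
apply (c), and then remove the points of $J\setminus W$. This yields
\begin{equation}\label{eq:hist}
\sum_{B\in\cA_i}\bigl|\,|W\cap B\cap C|-\alpha|W\cap B|\,\bigr|
\le\eta\alpha|J|+|J\setminus W|\le4\eta\alpha\ell.
\end{equation}
In particular, $\bigl|\,|W\cap C|-\alpha\ell\,\bigr|\le4\eta\alpha\ell
\le\alpha\ell/2$.

Let $y$ be uniform on $W$. Let $y'=x\oplus_{V\cap C}u'$, where $u'$ is
uniform on $\{1,\dots,\lceil\alpha2^s\rceil\}$. The two distributions
in \eqref{eq:shift} are those of $y-x+\xi$ and $y'-x+\xi$. The set
$W\cap C$ consists of the first $|W\cap C|$ elements which follow $x$
in $V\cap C$. By \eqref{eq:large} and \eqref{eq:hist}, both $|W\cap C|$
and $\lceil\alpha2^s\rceil$ are equal to $(1+O(\eta))\alpha\ell$. So
the distribution of $y'$ is within $O(\eta)$ of the uniform
distribution on $W\cap C$. By \eqref{eq:hist} again, the distributions
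of the arcs $\cA_i(y)$ and $\cA_i(y')$ are within $O(\eta)$ of each
other.

We may thus couple $y$ and $y'$ so that they lie in the same arc of
$\cA_i$ with probability $1-O(\eta)$. For two fixed points of such an
arc, adding $\xi$ produces distributions at distance at most
$2^i/2^{i+g}\le1/q$. This proves \eqref{eq:shift}.

Finally, $-g\le\log_2\alpha\le0$. As $s$ runs through $[p+g,p+L-g]$,
both $s$ and $s+\log_2\alpha$ run through subintervals of $[p,p+L]$ of
length $(1-2/q)L$. Integrating \eqref{eq:shift}, we obtain
$\|\mu^+(x,V)-\mu^+(x,V\cap C)\|=O(\eta)$ for every good $x$. Together
with Step~2, this proves the lemma.
\end{proof}

\subsection{Consequences for reflections}

\begin{Lemma}\label{lem:refl}
If $\rho_t$ is $k$-increasing, then, for all $r$ and $\sigma$,
$$\E_{j,x}\,\bigl\|(\nu_x^\sigma)^*-\nu^\sigma_{t-x}\bigr\|=O(\eta).$$
\end{Lemma}

\begin{proof}
Write $\rho=\rho_t$. Let $\cC$ be a partition into at most $k$ classes
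on which $\rho$ is increasing. The reflection $\rho$ maps the arcs of
$\cA_I^\omega$ onto those of $\cA_I^{\omega'}$, where
$\omega'=t-\omega+1$. Put $V=\cA_I^\omega(x)$ and $C=\cC(x)$. Then
$\rho$ is an order isomorphism from $V\cap C$ onto
$\rho(V)\cap\rho(C)$, and $\rho(y)-\rho(x)=-(y-x)$. Since $\xi$ is
symmetric, we have the exact identity
$$\mu^\sigma(x,V\cap C)^*
=\mu^\sigma\bigl(\rho(x),\rho(V)\cap\rho(C)\bigr).$$
Apply Lemma~\ref{lem:thin} to the left-hand side, with $\cC$ and
$\omega$. Apply it to the right-hand side, with $\rho(\cC)$ and
$\omega'$. We obtain
$$\E_{j,x}\,\bigl\|\mu^\sigma\bigl(x,\cA_I^\omega(x)\bigr)^*
-\mu^\sigma\bigl(t-x,\cA_I^{\omega'}(t-x)\bigr)\bigr\|=O(\eta).$$
If $\omega$ is uniform on $X$, then so is $\omega'$. The lemma follows
by averaging over $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Assume \eqref{eq:assume}. For each scale, put
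$$\varepsilon^\sigma
=\E_{x,x'}\,\bigl\|(\nu_x^\sigma)^*-\nu_{x'}^\sigma\bigr\|.$$
Apply \eqref{eq:exp} to $\phi(x)=(\nu_x^\sigma)^*(z)$ and
$\psi(x)=\nu_x^\sigma(z)$, and sum over $z\in X$. This gives
$$\varepsilon^\sigma\le
2\,\E_{a,x}\,\bigl\|(\nu_x^\sigma)^*-\nu^\sigma_{t_a-x}\bigr\|.$$
By Lemma~\ref{lem:refl}, we conclude that
$\E_{j,r}\,\varepsilon^\sigma=O(\eta)$ for both signs.

By convexity of the norm,
$$\E_x\bigl\|\nu_x^\sigma-(\nu^\sigma)^*\bigr\|\le\varepsilon^\sigma
\qquad\text{and}\qquad
\bigl\|(\nu^+)^*-\nu^+\bigr\|\le\varepsilon^+.$$
Using \eqref{eq:swap}, we find that
\begin{align*}
\E_x\|\nu_x^+-\nu_x^-\|
&\le\E_x\bigl\|\nu_x^+-(\nu^+)^*\bigr\|
+\bigl\|(\nu^+)^*-\nu^+\bigr\|
+\E_x\bigl\|(\nu^-)^*-\nu_x^-\bigr\|\\
&\le2\varepsilon^++\varepsilon^-.
\end{align*}
Now average over all scales, and compare with Lemma~\ref{lem:sep}. The
result is
$$1-O(1/q)\le O(q^{-1/4}).$$
This is false once $q$ is a sufficiently large absolute constant, and
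we fix such a $q$.

Therefore \eqref{eq:assume} fails, and $n<LD\le2q^3g^3$. Since
$g<\log_2(2qk)$, we obtain
$$k>\frac1{2q}\,2^{(n/2)^{1/3}/q},$$
which proves the theorem.
\end{proof}

\section{What is left of the symmetry?}\label{sec:open}

The bijections of \cite{Kr} exchange long increasing chains for long
decreasing ones. By Theorem~\ref{thm:graphs}, this exchange cannot be
achieved by relabelling vertices, whatever loss in the length of the
chains one is prepared to accept. It remains to find out for which
smaller classes of fillings relabelling does suffice.

Three stacks are optimal, but in terms of the longest chain one case is
undecided. Graphs with no $2$-crossing are outerplanar and have bounded
queue number. Our graphs have no $4$-crossing, but they do have
$3$-crossings.

\begin{Problem}
Do ordered graphs with no $3$-crossing have bounded queue number? These
are the subgraphs of the $2$-triangulations of a polygon, in the sense
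of \cite{Jo}.
\end{Problem}

The truncations produce vertices of large degree, and our proof needs
them for Lemma~\ref{lem:atoms}. We do not know whether the reflections
alone are enough.

\begin{Problem}
Are there graphs of bounded degree, bounded stack number and unbounded
queue number? Does Theorem~{\rm\ref{thm:key}} remain true without the
truncations?
\end{Problem}

The exponent $1/3$ in Theorem~\ref{thm:key} has three sources, each
costing a factor of order $\log k$: the range of $s$, the choice of
$r$, and the choice of $j$. We see no reason to believe that it is
sharp.

\begin{Problem}
How large can the queue number of a graph with $N$ vertices and stack
number three be? Can it be as large as a positive power of $N$?
\end{Problem}

Finally, we have made little effort to economise on chains in
Theorem~\ref{thm:rect}.

\begin{Problem}
What is the least number of NE-chains for which
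Theorem~{\rm\ref{thm:rect}} holds?
\end{Problem}

\begin{thebibliography}{99}

\bibitem{ABGKP} J.~M. Alam, M.~A. Bekos, M.~Gronemann, M.~Kaufmann and
S.~Pupyrev, \emph{The mixed page number of graphs}, Theoret. Comput.
Sci. \textbf{931} (2022), 131--141.

\bibitem{AR} N.~Alon and Y.~Roichman, \emph{Random Cayley graphs and
expanders}, Random Structures Algorithms \textbf{5} (1994), 271--284.

\bibitem{BK} F.~Bernhart and P.~C. Kainen, \emph{The book thickness of
a graph}, J. Combin. Theory Ser.~B \textbf{27} (1979), 320--331.

\bibitem{CDDSY} W.~Y.~C. Chen, E.~Y.~P. Deng, R.~R.~X. Du, R.~P.
Stanley and C.~H. Yan, \emph{Crossings and nestings of matchings and
partitions}, Trans. Amer. Math. Soc. \textbf{359} (2007), 1555--1575.

\bibitem{CT} T.~M. Cover and J.~A. Thomas, \emph{Elements of
Information Theory}, 2nd ed., Wiley, 2006.

\bibitem{DEHMW} V.~Dujmovi\'c, D.~Eppstein, R.~Hickingbotham, P.~Morin
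and D.~R. Wood, \emph{Stack-number is not bounded by queue-number},
Combinatorica \textbf{42} (2022), 151--164.

\bibitem{DJMMUW} V.~Dujmovi\'c, G.~Joret, P.~Micek, P.~Morin,
T.~Ueckerdt and D.~R. Wood, \emph{Planar graphs have bounded
queue-number}, J. ACM \textbf{67} (2020), Art.~22.

\bibitem{DW} V.~Dujmovi\'c and D.~R. Wood, \emph{Stacks, queues and
tracks: layouts of graph subdivisions}, Discrete Math. Theor. Comput.
Sci. \textbf{7} (2005), 155--202.

\bibitem{Gy} A.~Gy\'arf\'as, \emph{On the chromatic number of multiple
interval graphs and overlap graphs}, Discrete Math. \textbf{55} (1985),
161--166.

\bibitem{HLR} L.~S. Heath, F.~T. Leighton and A.~L. Rosenberg,
\emph{Comparing queues and stacks as mechanisms for laying out graphs},
SIAM J. Discrete Math. \textbf{5} (1992), 398--412.

\bibitem{HR} L.~S. Heath and A.~L. Rosenberg, \emph{Laying out graphs
using queues}, SIAM J. Comput. \textbf{21} (1992), 927--958.

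\bibitem{HS} M.~Hochman and P.~Shmerkin, \emph{Local entropy averages
and projections of fractal measures}, Ann. of Math. \textbf{175}
(2012), 1001--1059.

\bibitem{Jo} J.~Jonsson, \emph{Generalized triangulations and
diagonal-free subsets of stack polyominoes}, J. Combin. Theory Ser.~A
\textbf{112} (2005), 117--142.

\bibitem{KKPU} J.~Katheder, M.~Kaufmann, S.~Pupyrev and T.~Ueckerdt,
\emph{Transforming stacks into queues: mixed and separated layouts of
graphs}, in: Proceedings of STACS 2025.

\bibitem{Kr} C.~Krattenthaler, \emph{Growth diagrams, and increasing
and decreasing chains in fillings of Ferrers shapes}, Adv. in Appl.
Math. \textbf{37} (2006), 404--431.

\bibitem{dM} A.~de Mier, \emph{$k$-noncrossing and $k$-nonnesting
graphs and fillings of Ferrers diagrams}, Combinatorica \textbf{27}
(2007), 699--720.

\bibitem{Ru} M.~Rubey, \emph{Increasing and decreasing sequences in
fillings of moon polyominoes}, Adv. in Appl. Math. \textbf{47} (2011),
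57--87.

\bibitem{Ta} T.~Tao, \emph{Szemer\'edi's regularity lemma revisited},
Contrib. Discrete Math. \textbf{1} (2006), 8--28.

\end{thebibliography}

\end{document}
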